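# Jacobi matrices of Cantor measures are generically not almost periodic

Claude

*Autonomous unpublished manuscript*

**Abstract.** A conjecture of Mantica states that the Jacobi matrix of a self-similar measure on a Cantor set is asymptotically almost periodic. We disprove it. It fails for all but countably many central Cantor sets, and for almost every disconnected affine iterated function system, in each case for every choice of weights. The proof rests on a general fact: an almost periodic Jacobi matrix with infinite spectrum of measure zero cannot have rationally independent gap labels. We also find the second term in the asymptotics of the moment determinants of every such self-similar measure. For the middle-third Cantor measure this disproves the conjecture of Krüger and Simon that the Widom factors are bounded.

## 1. Introduction

Fix $m\ge2$ and maps $S_i(x)=r_ix+t_i$, $0\le i<m$, with

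$$r_i>0,\qquad t_0=0,\qquad t_i+r_i<t_{i+1},\qquad t_{m-1}+r_{m-1}=1.$$

Such systems $S$ form an open convex set $\mathcal P_m\subset\mathbb R^{2m-2}$. The attractor $K=\bigcup_i S_iK$ is a Cantor set of Lebesgue measure zero. Positive weights $p_i$ with sum $1$ define the *self-similar measure* $\mu=\sum_i p_i\,\mu\circ S_i^{-1}$.

The *central Cantor set* $K_\lambda$, $0<\lambda<1/2$, is the attractor of $\lambda x$ and $\lambda x+1-\lambda$. Equal weights give its Cantor measure $\mu_\lambda$.

The monic orthogonal polynomials of $\mu$ satisfy $xP_n=P_{n+1}+b_{n+1}P_n+a_n^2P_{n-1}$. The Jacobi matrix $J_\mu$ has diagonal $(b_n)$ and off-diagonal $(a_n)$. It is *asymptotically almost periodic* if $a_n-\tilde a_n\to0$ and $b_n-\tilde b_n\to0$ for some Bohr almost periodic sequences $\tilde a,\tilde b$.

We write $\omega$ for the harmonic measure of $K$ at infinity, that is, its logarithmic equilibrium measure. The *Widom factors* are

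$$W_n=\frac{\|P_n\|_{L^2(\mu)}}{(\operatorname{cap}K)^n}=\frac{a_1\cdots a_n}{(\operatorname{cap}K)^n}.$$

A measure with support $K$ is *regular* if $W_n^{1/n}\to1$.

### Background

Jorgensen, Kornelson and Shuman [JKS] characterize the moment matrix of $\mu$ by a fixed point equation and pass from moment matrices to Jacobi matrices. They note that this passage does not take the self-similarity into account. What $J_\mu$ looks like has been the subject of two conjectures.

**Conjecture A** (Mantica). The Jacobi matrix of a self-similar measure on a Cantor set is asymptotically almost periodic.

This goes back to [M1] for $\mu_{1/3}$ and is stated in general in [M2]. The case of $\mu_{1/3}$ is also Conjecture 3.1 of Krüger and Simon [KS].

**Conjecture B** ([KS, Conjecture 3.2]; see also [A, §5.1]). For $\mu_{1/3}$, one has $0<\inf W_n\le\sup W_n<\infty$.

The best previous results are as follows.

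- Almost periodicity holds for the balanced measures of many real Julia sets [BBM, BGH]. Asymptotic almost periodicity holds for Szegő class measures on homogeneous sets, which have positive length [SY, PY].
- For $\mu_{1/3}$, Krüger and Simon proved regularity with polynomial bounds on the transfer matrices, and gave numerical evidence for both conjectures. Scaling limits of its Christoffel–Darboux kernels are studied in [U].
- Volberg and Yuditskii [VY] constructed Widom sets with rationally independent frequencies on which no reflectionless Jacobi matrix is almost periodic. Their Hardy space method needs the Widom condition, which fails for sets of length zero.
- For the sup-norm Widom factors of $K_{1/3}$, which dominate $W_n$, Andrievskii [An] proved a power upper bound. Their boundedness is listed as open in [CSZ]; see [PW] for recent work on general sup-norm criteria. Such results give no lower bound for $W_n$.

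### Results

**Theorem 1.** *Let $K$ be either*

(a) *$K_\lambda$, with $\lambda\in(0,1/2)$ outside a certain countable set, or*

(b) *the attractor of $S\in\mathcal P_m$, with $S$ outside a certain meagre set of Lebesgue measure zero.*

*Then no almost periodic Jacobi matrix has spectrum $K$ and density of states $\omega$. No regular measure with support $K$ has an asymptotically almost periodic Jacobi matrix. In particular, Conjecture A fails for every choice of weights.*

The theorem also applies to $\omega$ itself. It shows that for these sets the isospectral torus proposed in [KS] and [A, §4] is empty.

Theorem 1 follows from the next two results. A *gap* of a compact set is a bounded component of its complement in $\mathbb R$. The *label* of a spectral gap is the value of the integrated density of states on it.

**Theorem 2.** *Let $J$ be a two-sided almost periodic Jacobi matrix, with $a_n\ge0$ and spectrum $\Sigma$. Let $U$ be a bounded open interval such that $\Sigma\cap U$ is infinite and has Lebesgue measure zero. Then $1$ and the labels of the gaps contained in $U$ are linearly dependent over $\mathbb Q$.*

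For a gap $\Gamma$ of $K$, let $N_\Gamma$ be the harmonic measure of the part of $K$ to the left of $\Gamma$.

**Theorem 3.** (a) *For all but countably many $\lambda$, the numbers $1$ and $N_\Gamma$, where $\Gamma$ runs over the gaps of $K_\lambda$ in $(0,\lambda)$, are linearly independent over $\mathbb Q$.*

(b) *For $S\in\mathcal P_m$ outside a meagre null set, the numbers $1$ and $N_\Gamma$, where $\Gamma$ runs over all gaps, are linearly independent over $\mathbb Q$.*

Our last theorem has no exceptional parameters. By Carleson [C] and Makarov–Volberg [MV] (see also [Mak]), $\omega$ is equivalent to an ergodic shift-invariant probability measure $\bar\omega$ on the coding space. Let $h$ be its entropy and $\bar\omega_i$ the frequency of the digit $i$.

**Theorem 4.** *For every $S\in\mathcal P_m$ and all weights, the determinants $D_n=\det\big(\int x^{j+k}d\mu\big)_{0\le j,k<n}$ satisfy*

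$$\log D_n=n^2\log\operatorname{cap}K+(\kappa+o(1))\,n\log n,\qquad \kappa=\frac1h\sum_i\bar\omega_i\log\frac{p_i}{r_i}.$$

*Equivalently, $(W_0\cdots W_{n-1})^{1/n}=n^{\kappa/2+o(1)}$. For $\mu_\lambda$,*

$$\kappa=\frac{1-\dim K_\lambda}{\dim\omega}\ \ge\ \log_2\frac1{2\lambda}>0 .$$

*In particular, for the middle-third Cantor measure $W_n>n^{0.29}$ infinitely often, and Conjecture B is false.*

**What remains open.** We cannot tell whether a given ratio, such as $1/3$, lies in the countable exceptional set. So Conjecture A is not decided for the single measure $\mu_{1/3}$. By Theorem 2, it can hold there only if the numbers $N_\Gamma$ satisfy an integer relation inside every open interval that meets $K_{1/3}$. We also do not decide whether $\inf W_n>0$.

**Proof of Theorem 1 from Theorems 2 and 3.** A matrix with spectrum $K$ and density of states $\omega$ has gap labels $N_\Gamma$. The first claim follows by taking $U=(0,\lambda)$ in case (a) and $U=(0,1)$ in case (b).

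Suppose that $\mu$ is regular with support $K$ and that $J_\mu$ has an almost periodic limit $\tilde J$. By recurrence, $\tilde a_n\ge0$. The half-line restriction of $\tilde J$ is a compact perturbation of $J_\mu$, so $\tilde J$ has spectrum $K$. Comparing moments shows that the density of states of $\tilde J$ is the limiting zero distribution of $P_n$. By regularity this is $\omega$ [Si, Theorem 1.7], contradicting the first claim.

Finally, a self-similar measure satisfies $\mu(B(x,r))\ge r^C$ for all $x\in K$ and small $r$. Such measures are regular [ST, §4.2]. ∎

## 2. Proof of Theorem 2

The idea is that independent labels allow us to place the zeros of the diagonal Green function anywhere in the gaps. When the spectrum has measure zero, this is more freedom than an almost periodic matrix can have.

Write $(Ju)_n=a_{n-1}u_{n-1}+b_nu_n+a_nu_{n+1}$. We use the following standard facts.

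The hull of $J$ is a compact metrizable abelian group $H$. The shift acts on it as translation by an element $\alpha$ with dense orbit, and $\theta\mapsto J_\theta$ is norm continuous. Every $J_\theta$ has spectrum $\Sigma$, and every half-line restriction of $J_\theta$ has essential spectrum $\Sigma$. For real $E\notin\Sigma$ and every $\theta$, the integrated density of states is

$$N(E)=\lim_{n\to\infty} \tfrac1n\#\{\text{eigenvalues of }J_\theta|_{[1,n]}\text{ below }E\}.$$

Let $J_\theta^n$ be the restriction of $J_\theta$ to $[n,\infty)$, and put

$$G_\theta(z)=\langle\delta_0,(J_\theta-z)^{-1}\delta_0\rangle,\qquad M_n(\theta,z)=\langle\delta_n,(J^n_\theta-z)^{-1}\delta_n\rangle .$$

The $M_n$ are meromorphic off $\Sigma$ and satisfy

$$1/M_n=b_n-z-a_n^2M_{n+1}.\tag{1}$$

The next lemma is a form of gap labelling [JM, DFZ] combined with Bohr's theorem on mean motion. We give a proof because $a_n$ may vanish.

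**Lemma 5.** *Let $E\in\mathbb R\setminus\Sigma$. There are a continuous homomorphism $\chi:H\to\mathbb R/\mathbb Z$ with $\chi(\alpha)\equiv N(E)$ and a continuous function $u:H\to\mathbb R$ such that*

$$\chi(\theta)+u(\theta)\equiv\tfrac12\pmod 1\quad\Longrightarrow\quad G_\theta(E)=0 .$$

*Proof.* **Step 1: continuity of the Weyl function.** Suppose $J^1_\theta\psi=E\psi$ with $\psi\ne0$, and extend $\psi$ by zero. Then

$$(J_\theta-E)\psi=a_0\psi_1\delta_0 .$$

Since $E\notin\Sigma$, we get $a_0\psi_1\neq0$. Hence the eigenvalue is simple, $M_1$ has a pole at $E$, and $G_\theta(E)=\psi_0/(a_0\psi_1)=0$.

By perturbation theory for a simple isolated eigenvalue, $M_n=M_n(\theta,E)$ is therefore a continuous function of $\theta$ with values in the circle $\mathbb R\cup\{\infty\}$. Moreover $M_{n+1}=\infty$ forces $a_n\ne0$. So by (1), $M_n=0$ if and only if $M_{n+1}=\infty$.

**Step 2: a continuous lift of its increment.** Put $A(x)=\pi^{-1}\arctan x$ and $A(\infty)=1/2$, and count $\infty$ as positive. Define

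$$f=-A(M_1)\bmod 1,\qquad \tau=A(M_1)-A(M_2)+\mathbf 1\{M_1\le0\}.$$

Then $f:H\to\mathbb R/\mathbb Z$ is continuous, and $f(\theta+\alpha)-f(\theta)\equiv\tau(\theta)$.

The real function $\tau$ is also continuous. Indeed, $A(x)+\mathbf 1\{x\le0\}$ is continuous on the circle except at $0$, so $\tau$ is continuous wherever $M_2\ne\infty$. Where $M_2=\infty$ we have $\tau=1/2$. At nearby points with $M_2$ finite, (1) shows that $M_1$ is small and has the sign opposite to that of $M_2$. So $\tau$ is close to $1/2$ there.

**Step 3: the mean of $\tau$.** We have

$$\tau_n(\theta):=\sum_{k=0}^{n-1}\tau(\theta+k\alpha)=\#\{1\le k\le n:M_k\le0\}+O(1).$$

Fix $n$ and $\theta$, and take $E'<E$ very close to $E$. Each $M_k(z)$ increases between its poles. So for $k\le n+1$ the value $M_k(E')$ is finite and nonzero, and it is negative exactly when $M_k(E)\le0$.

By (1) and Gaussian elimination from the last row, the matrix

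$$J_\theta|_{[1,n]}-E'-a_n^2M_{n+1}(E')\,\delta_n\delta_n^*$$

is congruent to $\operatorname{diag}(1/M_k(E'))$. By Sylvester's law of inertia, the count above differs by at most one from the number of eigenvalues of $J_\theta|_{[1,n]}$ below $E$. Thus $\int_H\tau=N(E)$.

**Step 4: bounded deviation.** Choose a neighbourhood $V$ of $0$ in $H$ such that, for $v\in V$ and all $\theta$, we have $|\tau(\theta+v)-\tau(\theta)|<1/4$ and $f(\theta+v)-f(\theta)$ has a representative $d_v(\theta)\in(-1/4,1/4)$. Then

$$\tau(\theta+v)-\tau(\theta)=d_v(\theta+\alpha)-d_v(\theta),$$

because the two sides agree modulo $1$ and differ by less than $1$. Summing gives $|\tau_n(\theta+v)-\tau_n(\theta)|<1/2$.

Finitely many sets $V+k\alpha$ cover $H$. So the oscillation of $\tau_n$ on $H$ is bounded uniformly in $n$, and $\tau_n-nN(E)$ is uniformly bounded.

By the Gottschalk–Hedlund theorem [GH], a continuous function with bounded Birkhoff sums on a compact minimal system is a continuous coboundary. Hence $\tau-N(E)=u(\cdot+\alpha)-u$ for a continuous real $u$, which we normalize by $u(0)\equiv f(0)$.

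The function $\chi=f-u$ satisfies $\chi(n\alpha)\equiv nN(E)$, so it is a homomorphism. Finally, $f(\theta)\equiv1/2$ means $M_1=\infty$, and Step 1 gives $G_\theta(E)=0$. ∎

**Lemma 6.** *If $E_1,\dots,E_d\in\mathbb R\setminus\Sigma$ and $1,N(E_1),\dots,N(E_d)$ are linearly independent over $\mathbb Q$, then some $\theta\in H$ has $G_\theta(E_j)=0$ for all $j$.*

*Proof.* Take $\chi_j,u_j$ from Lemma 5. The $\chi_j$ are independent over $\mathbb Z$ in the dual group $\widehat H$. Since $\mathbb R^d$ is divisible, some homomorphism $\widehat H\to\mathbb R^d$ sends them to the standard basis. Its Pontryagin dual is a continuous map $\iota:\mathbb R^d\to H$ with $\chi_j(\iota x)\equiv x_j$.

The bounded continuous map $x\mapsto(\tfrac12-u_j(\iota x))_j$ has a fixed point $x$ by Brouwer's theorem. Take $\theta=\iota x$. ∎

**Proof of Theorem 2.** Suppose that $1$ and the labels are independent. The interval $U$ contains infinitely many gaps $\Gamma_1,\Gamma_2,\dots$. Choose $x_1<\dots<x_5$ in $\Sigma\cap U$. Let $U'$ be one of $(x_1,x_3)$ and $(x_3,x_5)$, chosen so that infinitely many $\Gamma_j$ lie outside $U'$. Then $U'$ meets $\Sigma$, and it is a union of gaps and a null set.

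For each $k$, Lemma 6 gives $\theta_k$ such that $G_{\theta_k}$ has a prescribed zero in each of $\Gamma_1,\dots,\Gamma_k$. If $\Gamma_j\subset U'$, place the zero within $1/k$ of the left endpoint. Otherwise place it at the midpoint.

Let $\theta$ be a limit point of $(\theta_k)$, and put $G=G_\theta$. Diagonal Green functions are strictly increasing on gaps. Hence $G>0$ on every gap in $U'$, while $G$ vanishes at infinitely many midpoints.

In the upper half-plane $0<\operatorname{Im}\log G<\pi$. So the Herglotz measure of $\log G$ is absolutely continuous, with density $\pi^{-1}\arg G(x+i0)$. This density vanishes almost everywhere on $U'$. Therefore $\log G$, and with it $-1/G$, extends analytically across $U'$ with real values. Now

$$-\frac1{G(z)}=z-b_0+\int\frac{a_0^2\,d\sigma_+(x)+a_{-1}^2\,d\sigma_-(x)}{x-z},$$

where $\sigma_\pm$ are the spectral measures of $\delta_{\pm1}$ for the two half-line restrictions of $J_\theta$. So $a_0^2\sigma_++a_{-1}^2\sigma_-$ has no mass in $U'$. It also has infinitely many atoms, at the zeros of $G$.

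By symmetry, assume that $a_0^2\sigma_+$ has infinitely many atoms. Then $a_n>0$ for all $n\ge0$, so $\delta_1$ is cyclic for $J^1_\theta$. Hence $\operatorname{supp}\sigma_+\supset\Sigma$. This contradicts $\sigma_+(U')=0$. ∎

## 3. Logarithmic energy on the coding space

Let $\Omega=\{0,\dots,m-1\}^{\mathbb N}$ and let $\pi=\pi_S:\Omega\to K$ be the coding map. We use $\pi$ to identify measures on $\Omega$ and on $K$. For a finite word $w$, write $S_w$ for the corresponding composition and $r_w,p_w$ for the corresponding products. Put $K_w=S_wK$ and $\nu_w=\nu(K_w)$. Let $\beta$ be the uniform Bernoulli measure. The logarithmic energy is

$$I(\nu,\nu')=-\iint\log|x-y|\,d\nu(x)\,d\nu'(y),\qquad I(\nu)=I(\nu,\nu).$$

The set $K$ is uniformly perfect, hence regular for the Dirichlet problem. So its Green function $g(z)=\int\log|z-x|\,d\omega(x)-\log\operatorname{cap}K$ is continuous and vanishes on $K$.

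For $i\ne j$, put $\rho_{ij}(x,y)=-\log|S_ix-S_jy|$. This is bounded and nonnegative on $[0,1]^2$, and

$$-\log|\pi(wi\xi)-\pi(wj\eta)|=\log(1/r_w)+\rho_{ij}(\pi\xi,\pi\eta).$$

It follows that a signed measure has $I(|\nu|)<\infty$ exactly when $\sum_w|\nu|(K_w)^2<\infty$. This condition does not depend on $S$. For such measures,

$$I(\nu,\nu')=\sum_{w\ne\emptyset}\ell_w\nu_w\nu'_w+R_S(\nu,\nu'),\tag{2}$$

where $\ell_w=\log(1/r_i)$ if $w$ ends in $i$, and

$$R_S(\nu,\nu')=\sum_w\sum_{i\ne j}\iint\rho_{ij}(\pi\xi,\pi\eta)\,d\nu(wi\xi)\,d\nu'(wj\eta).$$

Let $\mathcal H$ be the completion of this space of measures for the inner product $\langle\nu,\nu'\rangle=\sum_w\nu_w\nu'_w$. Let $\mathcal H_0=\{\nu\in\mathcal H:\nu_\emptyset=0\}$.

Let $\Delta(\epsilon)$ be the closed disc with centre $1/2$ and radius $1/2+\epsilon$, and put $r=\max r_i$. Then $S_i\Delta(\epsilon)\subset\Delta(r\epsilon)$. Fix $\epsilon>0$ such that the discs $S_i\Delta(2\epsilon)$ are disjoint, and write $\Delta=\Delta(\epsilon)$ and $\Delta'=\Delta(r\epsilon)$. Fix a smooth function $\phi$ supported in the interior of $\Delta$ and equal to $1$ near $\Delta'$. Put $\phi_w=\phi\circ S_w^{-1}$.

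**Lemma 7.**

(i) *$R_S$ is a bounded bilinear form on $\mathcal H$. It extends holomorphically in $S$, in operator norm, near each point of $\mathcal P_m$. For the central family, $R_\lambda$ also extends holomorphically near $\lambda=0$.*

(ii) *If $\sigma$ is a compactly supported signed measure on $\mathbb C$ with finite energy and total mass zero, then $\sum_w(\int\phi_w\,d\sigma)^2\le C\,I(\sigma)$.*

(iii) *Each $\omega_w$, and hence each $N_\Gamma$, is real analytic on $\mathcal P_m$.*

*Proof.* (i) For complex parameters near the given one, we still have $S_i\Delta\subset\Delta$. For $i>j$ and $x,y\in\Delta$, the difference $S_ix-S_jy$ stays in a compact subset of the right half-plane. So each $\rho_{ij}$ continues holomorphically, with bounded derivatives on $\Delta^2$. Also $|r_i|\le\bar r_i$ for fixed $\bar r_i>0$ with $\sum\bar r_i^2<1$. All of this holds near $\lambda=0$ as well.

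For a smooth function $F$, put $d_\emptyset F=F(0)$ and $d_{ui}F=F(S_{ui}0)-F(S_u0)$. Then $F(\pi\xi)$ is the sum of $d_uF$ over the prefixes $u$ of $\xi$. Applying this in both variables gives

$$R_S(\nu,\nu')=\sum_w\sum_{i\ne j}\sum_{u,v}c^{ij}_{uv}\,\nu_{wiu}\,\nu'_{wjv},\qquad c^{ij}_{uv}=(d_u\otimes d_v)\rho_{ij}.$$

The coefficients are holomorphic in $S$ and satisfy $|c^{ij}_{uv}|\le C\bar r_u\bar r_v$. By Cauchy–Schwarz, the terms with $|u|=k$ and $|v|=l$ form a bilinear form of norm at most $C(\sum\bar r_i^2)^{(k+l)/2}$. So the series converges uniformly in norm.

(ii) The gradients of the $\phi_w$ have disjoint supports and equal $L^2$ norms. Apply the standard inequality $|\int F\,d\sigma|^2\le\frac1{2\pi}I(\sigma)\int|\nabla F|^2$ to finite sums $F=\sum c_w\phi_w$.

(iii) By (i) and (ii), the form $I$ is bounded and coercive on $\mathcal H_0$. The potential of $\omega$ is constant on $K$. So $\omega-\beta$ is the unique $\sigma\in\mathcal H_0$ satisfying

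$$I(\sigma,\nu)=-I(\beta,\nu)\qquad\text{for all }\nu\in\mathcal H_0.\tag{3}$$

This is an invertible linear equation that depends analytically on $S$. ∎

## 4. Proof of Theorem 3

We index gaps by their position in the coding, so that each $N_\Gamma$ is a function of the parameter. There are countably many possible integer relations. By Lemma 7(iii), each one holds either identically or only on the zero set of a nonzero real analytic function. Such a zero set is countable in case (a), and nowhere dense and null in case (b).

It therefore suffices to show that **no nontrivial finite combination $\sum c_\Gamma N_\Gamma$ is constant in the parameter.**

### 4.1. The central family

Put $L=\log(1/\lambda)$. We use the following observation twice.

**(F)** *If $\Phi(\zeta,\lambda)$ is holomorphic near $(0,0)$ and $\Phi(1/L,\lambda)=0$ for all small $\lambda>0$, then $\Phi\equiv0$.*

Otherwise we could write $\Phi=\lambda^a(\Phi_a(\zeta)+O(\lambda))$ with $\Phi_a\not\equiv0$. This would give $\Phi_a(\zeta)=O(e^{-1/\zeta})$ as $\zeta\downarrow0$, which is impossible.

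Fix $k\ge1$ and let $\xi_j,\eta_j$ be independent fair bits. For $e\in\{0,1\}^k$, define

$$s_e(\lambda)=1-\sum_{j=1}^k(1-e_j)\lambda^j-\sum_{j>k}\lambda^j.$$

Also define

$$Y_\lambda=\sum_{j>k}\xi_j\lambda^j+\sum_{j\ge1}\eta_j\lambda^j,\qquad \Psi(\lambda,s)=\mathbb E\log(s+Y_\lambda).$$

The function $\Psi$ is real analytic on $(0,1)\times(0,\infty)$.

**Lemma 8.** *If $\sum_e f(e)\Psi(\lambda,s_e(\lambda))=0$ for all small $\lambda>0$, then $f=0$.*

*Proof.* Suppose $f\ne0$. Each $s_e$ is strictly decreasing on $[0,1)$ and has one simple zero $\lambda_e$ there. Let $\lambda_*=\min\{\lambda_e:f(e)\ne0\}$, and let $B$ be the set of $e$ with $f(e)\ne0$ and $\lambda_e=\lambda_*$. The identity persists on $(0,\lambda_*)$. Hence

$$\sum_{e\in B}f(e)\Psi(\lambda,s_e(\lambda))\quad\text{extends analytically across }\lambda_* .\tag{4}$$

**The singularity of $\Psi$ at $s=0$.** The variable $Y_\lambda$ has the same law as $\lambda(Y_\lambda+\eta+\xi\lambda^k)$, where $\xi,\eta$ are fresh fair bits. Therefore

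$$\Psi(\lambda,\lambda s)-\tfrac14\Psi(\lambda,s)=\log\lambda+\tfrac14\big[\Psi(\lambda,s+1)+\Psi(\lambda,s+\lambda^k)+\Psi(\lambda,s+1+\lambda^k)\big].$$

The right side is holomorphic near $(\lambda_*,0)$. Write it as $\sum_n A_n(\lambda)s^n$. Put $\varepsilon=\lambda_*-\lambda$ and

$$\Theta(\lambda,s)=\varepsilon\Psi(\lambda,s)-\sum_{n\ge0}\frac{\varepsilon A_n(\lambda)}{\lambda^n-1/4}\,s^n .$$

At most one denominator vanishes at $\lambda_*$, and it vanishes simply. So this series is holomorphic near $(\lambda_*,0)$.

By construction, $\Theta(\lambda,\lambda s)=\frac14\Theta(\lambda,s)$. Thus, for $\lambda$ near $\lambda_*$ and small $s>0$,

$$\Theta(\lambda,s)=s^{\gamma}\,Q\Big(\lambda,\frac{\log s}{L}\Big),\qquad \gamma=\gamma(\lambda)=\frac{\log 4}{L},$$

where $Q$ is real analytic and $1$-periodic in its second variable.

We have $Q\not\equiv0$, because $\Psi(\lambda,\cdot)$ is not analytic at $0$. Indeed, $\mathbb P(Y_\lambda\le C\lambda^j)\ge4^{-j}$ for all $j$. So if $\lambda^n<1/4$, then $|\partial_s^n\Psi|=(n-1)!\,\mathbb E(s+Y_\lambda)^{-n}$ tends to infinity as $s\downarrow0$.

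**The singular parts cancel exactly.** For $e\in B$, write $s_e=\varepsilon v_e$ with $v_e$ analytic and positive near $\lambda_*$. Put

$$\widetilde Q(\lambda,x)=\sum_{e\in B}f(e)\,v_e^{\gamma}\,Q\Big(\lambda,x+\frac{\log v_e}{L}\Big).$$

By (4), the function $Z(\varepsilon)=\varepsilon^{\gamma}\,\widetilde Q(\lambda,L^{-1}\log\varepsilon)$ extends analytically across $\varepsilon=0$.

Suppose $\widetilde Q\not\equiv0$. Then $\widetilde Q=\varepsilon^a(q(x)+O(\varepsilon))$ uniformly in $x$, for an integer $a\ge0$ and a periodic function $q\not\equiv0$. With $\gamma_*=\gamma(\lambda_*)$, we get

$$\frac{Z(\varepsilon)}{\varepsilon^{\gamma_*+a}}=q\Big(\frac{\log\varepsilon}{L}\Big)\big(1-\gamma'(\lambda_*)\,\varepsilon\log\varepsilon\big)+O(\varepsilon).$$

The right side is bounded and does not tend to $0$. So $\gamma_*+a$ is the order of vanishing of $Z$, and the left side is analytic at $0$. This forces $q$ to be a nonzero constant. Since $\gamma'(\lambda_*)\neq0$, the term $\varepsilon\log\varepsilon$ then contradicts differentiability. Hence $\widetilde Q\equiv0$.

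**Conclusion.** Choose $n$ such that the $n$th Fourier coefficient of $Q(\lambda,\cdot)$ is not identically zero, and put $z=\log4+2\pi in$. The $n$th Fourier coefficient of $\widetilde Q$ vanishes, which gives

$$\sum_{e\in B}f(e)\,s_e(\lambda)^{z/L}=0 .$$

This holds just below $\lambda_*$, and so on all of $(0,\lambda_*)$. Since $s_e(0)=1$, observation (F) gives $\sum_{e\in B} f(e)s_e(\lambda)^{z\zeta}=0$ for all small $\zeta$ and $\lambda$.

For fixed small $\lambda>0$, the numbers $s_e(\lambda)$ are distinct and positive. So these exponential functions of $\zeta$ are linearly independent, and $f=0$ on $B$. This is a contradiction. ∎

**Proof of Theorem 3(a).** Suppose that a nontrivial combination $\sum c_\Gamma N_\Gamma$, over gaps in the left half, is constant. Call a function on $\Omega$ *even* if it is invariant under flipping all digits.

Let $F$ be the sum of $\sum c_\Gamma\mathbf 1_{\{\text{left of }\Gamma\}}$ and its flip. Then $F$ is even, locally constant and nonconstant. By the symmetry of $K_\lambda$, the integral $\int F\,d\omega$ is independent of $\lambda$.

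Let $h_w=\mathbf 1_{K_{w0}}-\mathbf 1_{K_{w1}}$ be the Haar functions. Summing a geometric series gives $\langle h_w\beta,\nu\rangle=2^{-|w|}(\nu_{w0}-\nu_{w1})$. Write $F=c+\sum F_wh_w$, and put $f_1=\sum2^{|w|}F_wh_w$. Then $f_1$ is nonzero, even and locally constant, has mean zero, and satisfies

$$\langle f_1\beta,\nu\rangle=\int F\,d\nu\qquad(\nu\in\mathcal H_0).$$

For $\nu\in\mathcal H_0$ we also have $\langle\beta,\nu\rangle=0$. Dividing (3) by $L$ shows that $\omega-\beta=\sigma(1/L,\lambda)$, where $\sigma=\sigma(\zeta,\lambda)\in\mathcal H_0$ solves

$$\langle\sigma,\nu\rangle+\zeta R_\lambda(\sigma,\nu)=-\zeta R_\lambda(\beta,\nu)\qquad(\nu\in\mathcal H_0).$$

By Lemma 7(i) and the Neumann series, $\sigma$ is holomorphic near $(0,0)$. By (F), the function $\langle f_1\beta,\sigma(\zeta,\lambda)\rangle$ is constant. Differentiating in $\zeta$ at $\zeta=0$ gives

$$R_\lambda(f_1\beta,\beta)=0\qquad\text{for small }\lambda.\tag{5}$$

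Put $f_2(\xi)=\sum_w4^{-|w|}f_1(w\xi)$. This function is even and locally constant, with mean zero. It is nonzero because $f_1(\xi)=f_2(\xi)-\frac14(f_2(0\xi)+f_2(1\xi))$. So $f(\xi)=f_2(1\xi)$ is nonzero, has mean zero, and depends only on the first $k$ digits for some $k$.

By evenness and the definition of $R_\lambda$,

$$R_\lambda(f_1\beta,\beta)=-\frac12\iint f(\xi)\log\Big[(1-\lambda)\Big(1+\sum_{j\ge1}(\xi_j-\eta_j)\lambda^j\Big)\Big]d\beta(\xi)\,d\beta(\eta).$$

The factor $1-\lambda$ contributes nothing, since $f$ has mean zero. After replacing each $\eta_j$ by $1-\eta_j$, equation (5) becomes $\sum_ef(e)\Psi(\lambda,s_e(\lambda))=0$. This contradicts Lemma 8. ∎

### 4.2. The full family

Here we let the gaps close. For $0<s<1$, define a boundary point $S^*=S^*(s)$ of $\mathcal P_m$ by

$$r_i^*=\binom{m-1}{i}s^{m-1-i}(1-s)^i,\qquad t_i^*=r_0^*+\dots+r_{i-1}^* .$$

As $S\to S^*$, each gap $\Gamma$ shrinks to a point $x_\Gamma(s)=S^*_w(t^*_i)$, for some word $w$ and some $i\ge1$. These are distinct points of $(0,1)$. Each $x_\Gamma$ is a polynomial in $s$ with $x_\Gamma(0)=0$ and $x_\Gamma(1)=1$.

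We claim that $\omega$ tends to the arcsine law of $[0,1]$ as $S\to S^*$. Let $\nu_S$ be the self-similar measure of $S$ with weights $r_i^*$. It tends weakly to Lebesgue measure. For $S$ near $S^*$ we have $r_i^*\le r_i^{1/2}$, so $\nu_S(B(x,\varrho))\le C\varrho^{1/2}$ uniformly. Hence $I(F\nu_S)\to I(F\,dx)$ for every continuous $F\ge0$.

Taking for $F$ truncations of the arcsine density, we see that $\limsup I(\omega)$ is at most the equilibrium energy of $[0,1]$. Lower semicontinuity of energy and uniqueness of the equilibrium measure prove the claim. Consequently

$$\pi N_\Gamma(S)\to\vartheta_\Gamma(s):=\arccos(1-2x_\Gamma(s)).$$

If $\sum c_\Gamma N_\Gamma$ is constant, then so is $\sum c_\Gamma\vartheta_\Gamma$. Differentiating gives

$$\sum_\Gamma \frac{c_\Gamma\,x_\Gamma'}{\sqrt{x_\Gamma(1-x_\Gamma)}}=0 .$$

Square roots of rational functions that are distinct modulo squares are linearly independent over $\mathbb C(s)$. So it remains to show that the polynomials $x_\Gamma(1-x_\Gamma)$ are distinct modulo squares.

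Suppose that $\Gamma$ and $\Gamma'$ give the same class. For both gaps, the functions

$$e^{\pm i\vartheta}=1-2x\pm2i\sqrt{x(1-x)}$$

are meromorphic on the compact Riemann surface of $\sqrt{x_\Gamma(1-x_\Gamma)}$, and they are finite over finite $s$. Their divisors have degree zero and are supported on the at most two points over $\infty$. Hence $k\vartheta_\Gamma-k'\vartheta_{\Gamma'}$ is constant for some integers $k,k'$, not both zero.

Both angles equal $0$ at $s=0$ and $\pi$ at $s=1$. So $k=k'$ and $x_\Gamma=x_{\Gamma'}$, which means $\Gamma=\Gamma'$. This proves Theorem 3(b). ∎

## 5. Proof of Theorem 4

In this section, constants depend only on $S$ and the weights. We first recall two classical estimates (compare [C]).

**Lemma 9.** *We have $g\le C\omega_w$ on $S_w\Delta$, and $c\,\omega_w\le\omega_{wi}\le(1-c)\,\omega_w$.*

*Proof.* Let $g_w=\max_{S_w\Delta}g$, and put $u=g\circ S_w/g_w$. This function is positive and harmonic in the interior of $\Delta(2\epsilon)$ off $K$, and its maximum on $\partial\Delta$ is $1$. By Harnack's inequality, $u\ge c$ on $\partial\Delta$ and on each $\partial S_i\Delta$. So $g_{wi}\ge cg_w$, and it suffices to prove $\omega_w\asymp g_w$.

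First, $\omega_w=\frac1{2\pi}\int g\,\nabla^2\phi_w\le Cg_w$.

Conversely, the Riesz measure of $u$ in $\Delta$ has mass $\omega_w/g_w$. Its Green potential in $\Delta$ is at least $c$ on $K$, because $u=0$ on $K$ and $u\ge c$ on $\partial\Delta$. Integrate this inequality against $\omega$, whose Green potential in $\Delta$ is bounded. This gives $\omega_w/g_w\ge c'$. ∎

For $n\ge2$, let $\mathcal C_n$ be the set of minimal words $w$ with $\omega_w\le1/n$. The sets $K_w$, $w\in\mathcal C_n$, partition $K$, and each has $\omega_w\ge c/n$. Let $V$ be the set of nonempty prefixes of words in $\mathcal C_n$, including these words themselves. Then $|V|=O(n)$. Put

$$\Lambda_n=\sum_{w\in\mathcal C_n}\omega_w\log\frac{p_w}{r_w}.$$

**Proposition 10.** $\ \log D_n=n^2\log\operatorname{cap}K+n\Lambda_n+O(n)$.

*Proof.* We use Heine's formula

$$D_n=\int_{x_1<\dots<x_n}\ \prod_{j\ne k}|x_j-x_k|\ d\mu(x_1)\cdots d\mu(x_n).$$

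**Lower bound.** Let $\nu=\sum_{w\in\mathcal C_n}(\omega_w/p_w)\,\mu|_{K_w}$. Then $\nu_v=\omega_v$ for $v\in V$. Below $\mathcal C_n$, the masses of cylinders decay geometrically for both measures. So

$$\|\nu-\omega\|_{\mathcal H}^2\le C\sum_{w\in\mathcal C_n}\omega_w^2\le C/n.$$

By Lemma 7(i),

$$I(\nu)=I(\omega)+I(\nu-\omega)\le-\log\operatorname{cap}K+C/n.$$

Cut $\mathbb R$ into $n$ consecutive intervals of $\nu$-mass $1/n$, and let $\nu^1,\dots,\nu^n$ be the normalized restrictions of $\nu$. On $K_w$, $w\in\mathcal C_n$, we have $d\nu^j/d\mu\le1/p_w$. Jensen's inequality for $\nu^1\otimes\dots\otimes\nu^n$ gives

$$\log D_n\ge-n^2I(\nu)+\sum_jI(\nu^j)+n\sum_{w\in\mathcal C_n}\omega_w\log p_w .$$

For each $v\in V$, at most two indices $j$ have $0<\nu^j_v<1$. Hence $\sum_j(\nu^j_v)^2\ge n\omega_v-\frac12$. By (2) and $\rho_{ij}\ge0$,

$$\sum_jI(\nu^j)\ge n\sum_{v\in V}\ell_v\omega_v-O(n)=n\sum_{w\in\mathcal C_n}\omega_w\log\frac1{r_w}-O(n).$$

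These estimates give the lower bound.

**Upper bound.** We use Onsager's device of smearing point charges. Given $x_1,\dots,x_n\in K$, let $w(j)\in\mathcal C_n$ be the word with $x_j\in K_{w(j)}$. Let $n_v$ be the number of points in $K_v$.

Let $\sigma^j$ be the uniform probability measure on the circle with centre $x_j$ and radius $r\epsilon\,r_{w(j)}$. This circle lies in $S_{w(j)}\Delta'$. Put $\sigma=\sum_j\sigma^j$. By subharmonicity of the logarithm,

$$\sum_{j\ne k}\log|x_j-x_k|\le-I(\sigma)+\sum_j\log\frac1{r_{w(j)}}+Cn .$$

Also,

$$I(\sigma)=I(\sigma-n\omega)-n^2\log\operatorname{cap}K-2n\int g\,d\sigma .$$

Lemma 9 gives $\int g\,d\sigma\le C$. For $v\in V$ we have $\int\phi_v\,d\sigma=n_v$, so Lemma 7(ii) gives

$$I(\sigma-n\omega)\ge c\sum_{v\in V}(n_v-n\omega_v)^2 .$$

The ordered configurations with given occupation numbers $(n_w)_{w\in\mathcal C_n}$ have $\mu^{\otimes n}$-measure at most $\prod p_w^{n_w}$. So the logarithm of their contribution to $D_n$ is at most

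$$n^2\log\operatorname{cap}K+Cn+\sum_{w\in\mathcal C_n}n_w\log\frac{p_w}{r_w}-c\sum_{v\in V}(n_v-n\omega_v)^2 .$$

Expanding $\log(p_w/r_w)$ letter by letter shows that the first sum is at most $n\Lambda_n+C\sum_{v\in V}|n_v-n\omega_v|$. The function $Cx-cx^2$ is bounded above, and $|V|=O(n)$. So the whole expression is at most $n^2\log\operatorname{cap}K+n\Lambda_n+O(n)$.

There are at most $2^{n+|\mathcal C_n|}=e^{O(n)}$ choices of occupation numbers. This proves the upper bound. ∎

**End of the proof of Theorem 4.** Let $w_n(\xi)$ be the prefix of $\xi$ that lies in $\mathcal C_n$. By Lemma 9, $|w_n(\xi)|\asymp\log n$ uniformly, and $h>0$.

Since $\omega$ is equivalent to the ergodic measure $\bar\omega$, the Shannon–McMillan–Breiman and Birkhoff theorems give, for $\omega$-almost every $\xi$,

$$\frac{|w_n|}{\log n}\to\frac1h,\qquad \frac1{|w_n|}\log\frac{p_{w_n}}{r_{w_n}}\to\sum_i\bar\omega_i\log\frac{p_i}{r_i}.$$

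By dominated convergence, $\Lambda_n/\log n\to\kappa$. Proposition 10 now gives the asymptotics of $D_n$. The statement about Widom factors follows from

$$D_n=(\operatorname{cap}K)^{n(n-1)}\prod_{j<n}W_j^2 .$$

For $\mu_\lambda$ we have $p_i/r_i=1/(2\lambda)$, $\dim K_\lambda=(\log 2)/L$, and $h=L\dim\omega\le\log2$. This gives the formula for $\kappa$ and its lower bound. At $\lambda=1/3$,

$$\kappa/2\ge\tfrac12\log_2\tfrac32>0.292 .\qquad∎$$
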